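\documentclass[preprint,11pt]{elsarticle}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Refined stratification and the logarithmic factor in the discrepancy of rotated boxes and balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stratified sampling produces $N$ points in the $d$-dimensional cube that estimate the volume of every rotated box, and of every ball, with error $O(N^{-1/2-1/(2d)}\sqrt{\log N})$. Beck's lower bounds have the same power of $N$ but no logarithm. Here a nested refinement of strata is used to remove the logarithm for all sets defined by a bounded number of linear inequalities. The bound holds for every probability measure and for all initial segments of a single sequence. This determines the optimal order for rotated boxes in every dimension $d\ge2$. Balls are shown to behave differently. Their combinatorial discrepancy has exact order $n^{1/2-1/(2d)}\sqrt{\log n}$, and the logarithm is unavoidable for worst-case densities with values in $[1/2,2]$. The case of balls under the exactly uniform measure is left open. Two applications are given, to rotated boxes and to one-bit sensing on the sphere.
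\end{abstract}

\maketitle

\section{Introduction}

A single sample set is often used to estimate the probabilities of a whole family of events. The largest error over the family is called the discrepancy of the sample. For a random design it has two sources: the variance of each individual estimate, and the cost of controlling all the estimates at once. For the basic rotation invariant families in $\R^d$, the first is well understood. This work concerns the second.

Schmidt \cite{Schmidt} began the study of such families. Beck \cite{Beck87} proved that every set of $N$ points in the unit cube has discrepancy at least $cN^{-1/2-1/(2d)}$, both for rotated boxes and for balls. Stratified sampling attains this order up to a factor $\sqrt{\log N}$, which comes from a union bound \cite{Beck84,BeckChen}. Matou\v{s}ek, Welzl and Wernisch \cite{MWW} obtained the corresponding upper bound for two-colorings of arbitrary point sets, and hence for arbitrary measures. The question left by these results is whether the factor $\sqrt{\log N}$ is needed.

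Matou\v{s}ek \cite{Mat95} removed it for half-spaces. His proof depends on the fact that a half-space has only $d$ parameters, so that about $N$ half-spaces can be distinguished at the resolution of the sample. Boxes and balls have more parameters. To our knowledge the factor has remained in the best upper bounds for both, even in the plane; see \cite{MatBook}, and \cite{ChenTrav} for polygons. In the other direction, the general bound of \cite{MWW} is sharp for certain abstract set systems \cite{Mat97,ARS}, but those examples do not come from Euclidean balls.

Recently, a gap of the same size was closed for the combinatorial discrepancy of axis-parallel boxes, by Wei \cite{Wei} in the plane and by Wengiel \cite{Wengiel} in higher dimensions (the latter also reports concurrent work of Lei). Ullrich \cite{Ullrich} proved related lower bounds for worst-case measures. These results concern polylogarithmic quantities and do not apply to the families considered here.

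Our construction resembles the Refined Stratified Sampling method of Shields, Teferra, Hapij and Daddazio \cite{Shields}. That method divides existing strata instead of replacing them, and each balanced division reduces variance. We use nested strata to control the union bound. Given a polytope, we follow a nested stratification downward only where two of its bounding hyperplanes meet. Elsewhere the polytope is a linear combination of half-spaces. The variance contributed by level $j$ decays geometrically in $j$, while the extra parameters of the polytope cost only a factor $\sqrt j$ at that level. The resulting series converges, and the logarithm disappears (Theorems \ref{thm:poly} and \ref{thm:seq}). We then prove that for balls no coloring method can do the same (Theorem \ref{thm:balls}).

The emphasis is on exact orders in fixed dimension, and constants are not optimized. The limits of the result for balls are discussed after its proof, and two applications follow.

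\section{Review of Discrepancy Methods}

Fix $d\ge2$ and $k\ge1$, and put
\[
\gamma=\frac12-\frac1{2d}.
\]
Let $\mathcal P_k$ be the family of Boolean combinations of at most $k$ half-spaces in $\R^d$. It contains all convex polytopes with at most $k$ facets. Let $\mathcal B$ be the family of closed balls. For a Borel probability measure $\mu$, a set $X$ of $N$ points and a family $\mathcal F$, define
\[
D(X,\mu,\mathcal F)=\sup_{F\in\mathcal F}\left|\frac{|X\cap F|}{N}-\mu(F)\right|.
\]
The combinatorial discrepancy is
\[
\disc(n,\mathcal F)=\max_{|X|\le n}\ \min_{\chi:X\to\{\pm1\}}\ \max_{F\in\mathcal F}\Bigl|\sum_{x\in X\cap F}\chi(x)\Bigr|.
\]
The bound of \cite{MWW} reads
\begin{equation}\label{eq:mww}
\disc(n,\mathcal P_k),\ \disc(n,\mathcal B)\le Cn^{\gamma}\sqrt{\log n}\qquad(n\ge2).
\end{equation}

Point sets may have repeated elements. Positive constants $c,C$ depend only on $d$ and $k$ and may change from line to line. We use $N$ for a sample size, $n$ for the number of points to be colored, and $j$ for a level of refinement.

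\subsection{Stratified sampling and variance reduction}

Divide a probability space into $N$ strata of equal probability and draw one point independently from each. The sample mean of a function $f$ has variance $N^{-1}\dist_{L^2(\mu)}(f,V)^2$, where $V$ is the space of functions constant on every stratum. Dividing strata enlarges $V$. This is the mechanism behind the refinement theorem of \cite{Shields}. Below, colorings are made orthogonal to a space $V$ built from nested strata, and squared distance from $V$ again plays the role of variance.

\subsection{Partial coloring}

The partial coloring method is due to Beck \cite{Beck81} and Spencer \cite{Spencer}. We use the version of Lovett and Meka \cite{LM}, with their tolerance parameter sent to zero by compactness.

\begin{fact}\label{f:lm}
Let $x_0\in[-1,1]^n$, let $v_1,\dots,v_m\in\R^n$, and let $\theta_1,\dots,\theta_m\ge0$ satisfy $\sum_l e^{-\theta_l^2/16}\le n/16$. There is $x\in[-1,1]^n$, with at least $n/2$ coordinates equal to $\pm1$, such that $|\langle x-x_0,v_l\rangle|\le\theta_l\|v_l\|_2$ for all $l$.
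\end{fact}

\subsection{Nets, partitions and sign patterns}

Three geometric results are needed. The first follows from the packing lemma \cite{CW,Haussler} by taking a maximal packing.

\begin{fact}\label{f:net}
For a finite $Y\subset\R^d$ and real $q\ge1$, there is a family $\mathcal N(Y,q)$ of at most $C_1q^d$ half-spaces such that every half-space agrees with one of them on all but at most $|Y|/q$ points of $Y$. Here $C_1=C_1(d)$.
\end{fact}

The second is Matou\v{s}ek's partition theorem \cite{Mat92} in dimension $d-1$, stated for points in general position.

\begin{fact}\label{f:part}
Let $Y\subset\R^{d-1}$ be finite, with no $d$ points on a hyperplane, and let $s$ be an integer with $d\le s<|Y|$. Then $Y$ can be partitioned into classes of size in $[s,2s)$, each enclosed in a (possibly unbounded) simplex, so that every hyperplane meets at most $C_0(|Y|/s)^{1-1/(d-1)}$ of the simplices. Here $C_0=C_0(d)\ge1$.
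\end{fact}

The original statement does not count simplices contained in the hyperplane. General position excludes these. For $d=2$, one takes consecutive blocks on the line.

The third follows from quantifier elimination and the standard bound on sign patterns of polynomials \cite[Sections 6.2 and 10.3]{MatLect}.

\begin{fact}\label{f:sign}
Let $\Psi(u,v)$ be a fixed first-order formula over the reals, with vector variables $u,v$. For any $v_1,\dots,v_r$, the list of truth values $(\Psi(u,v_l))_{l\le r}$ takes at most $(2r)^{C(\Psi)}$ values as $u$ varies.
\end{fact}

\section{Sample size reduction}

Colorings are converted into samples by repeated halving. The argument is standard \cite{MatBook} and serves both the upper and the lower bounds.

\begin{lemma}\label{lem:half}
Let $\mathcal F$ be $\mathcal P_k$ or $\mathcal B$.
\begin{enumerate}
\item[(a)] Every set $X$ of $2n$ points splits into two sets of $n$ points such that each half $X'$ satisfies $\bigl||X'\cap F|-\frac12|X\cap F|\bigr|\le\disc(2n,\mathcal F)$ for all $F\in\mathcal F$.
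\item[(b)] For every $\mu$ and $N$, with $X$ ranging over sets in the support of $\mu$,
\[
\inf_{|X|=N}D(X,\mu,\mathcal F)\le\sum_{i\ge0}\frac{\disc(2^{i+1}N,\mathcal F)}{2^iN}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\Delta=\disc(2n,\mathcal F)$ and take an optimal coloring of $X$. Some member of $\mathcal F$ contains $X$, so changing at most $\Delta/2$ signs makes the color classes equal in size. Every signed sum is then at most $2\Delta$ in absolute value. The quantity to be bounded is half of such a sum.

(b) The family has finite VC dimension, so the discrepancy of $2^sN$ independent samples from $\mu$ tends to zero almost surely as $s\to\infty$. Apply (a) $s$ times and add the errors.
\end{proof}

\section{Refined stratification for polyhedral sets}

Let $X\subset\R^d$ have $n$ points, and let $\pi:\R^d\to\R^{d-1}$ delete the last coordinate. Every subset of $X$ cut out by a half-space is also cut out by one whose boundary misses $X$. All these subsets therefore survive a sufficiently small perturbation of $X$. We may thus assume that no hyperplane of $\R^{d-1}$ contains the projections of $d$ points of $X$. Subsets inherit this property.

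Choose a constant integer $b\ge4$ so large that
\begin{equation}\label{eq:b}
\kappa:=k^2C_0\,b^{1-1/(d-1)}\qquad\text{satisfies}\qquad \kappa\cdot\frac4b\cdot(2b)^{1/d}\le\frac14 .
\end{equation}
This is possible because $1/d<1/(d-1)$. Put $\varepsilon=\min\{1/d,\,1/(32(C_1+1))\}$ and assume $n\ge n_0:=2b/\varepsilon$. Let $J\ge1$ be the largest integer with $(2b)^J\le\varepsilon n$, and set
\[
q_j=\bigl(\varepsilon n/(2b)^j\bigr)^{1/d}\qquad(1\le j\le J).
\]
Then $q_j\ge1$ and $q_J<(2b)^{1/d}$. The stratification is built as follows.

\begin{enumerate}
\item The only stratum of level $0$ is $X$.
\item Divide each stratum $Y$ of level $j<J$ by applying Fact \ref{f:part} to $\pi(Y)$ with $s=\lceil|Y|/b\rceil$. This gives at most $b$ children, each of size between $|Y|/b$ and $4|Y|/b$. The fact applies because $|Y|\ge n/b^j\ge db$.
\item To each child $Y$, with enclosing simplex $\Delta_Y$, attach the convex \emph{cell} $C_Y=\Delta_Y\times\R$. It contains $Y$.
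\item Let $V\subset\R^X$ be spanned by the vectors $\one_Y$ and $\one_{Y\cap H}$, where $Y$ is a stratum of level $j\in\{1,\dots,J\}$ and $H\in\mathcal N(Y,q_j)$.
\end{enumerate}

There are at most $b^j$ strata of level $j$, so
\begin{equation}\label{eq:dim}
\dim V\le\sum_{j=1}^Jb^j(C_1+1)q_j^d\le(C_1+1)\varepsilon n\le n/32 .
\end{equation}

\subsection{What does refinement gain?}

Refinement has two effects. The first is to reduce a polyhedral set to half-spaces, with few possibilities at each level.

\begin{lemma}\label{lem:dec}
There are families $\mathcal S_1,\dots,\mathcal S_J$ and $\mathcal Z$ of subsets of $X$ with the following properties.
\begin{enumerate}
\item[(i)] $|\mathcal S_j|\le C^j$, and each member is a union of at most $b\kappa^j$ strata of level $j$.
\item[(ii)] $|\mathcal Z|\le n^C$, and each member lies in a union of at most $\kappa^J$ strata of level $J$.
\item[(iii)] For every $P\in\mathcal P_k$ there are half-spaces $H_1,\dots,H_k$, sets $S_{ij}^\pm\in\mathcal S_j$ and $Z\in\mathcal Z$, and a vector $v\in V$ such that, on $X$,
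\begin{equation}\label{eq:dec}
\one_P=v+\sum_{j=1}^J\sum_{i=1}^k\bigl(\one_{S_{ij}^+\cap H_i}-\one_{S_{ij}^-\cap H_i}\bigr)+\one_Z .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On $X$ we can write $\one_P=\Phi(\one_{H_1},\dots,\one_{H_k})$, where $\Phi$ is a Boolean function and $H_i=\{\ell_i>0\}$ with $\ell_i$ affine. By moving them slightly, we take the hyperplanes $\partial H_i$ to be distinct and disjoint from $X$.

The \emph{type} of a cell is the set of sign vectors in $\{-,0,+\}^k$ that $(\ell_1,\dots,\ell_k)$ attains on it. Call a cell \emph{cornered} if one of these vectors has two zeros, that is, if the cell meets some $\partial H_i\cap\partial H_{i'}$ with $i\ne i'$. Such an intersection has dimension at most $d-2$, so its projection lies in a hyperplane of $\R^{d-1}$. By Fact \ref{f:part}, each stratum has at most $\kappa$ children with cornered cells.

Declare the root \emph{active}. A child of an active stratum is \emph{active} if its cell is cornered and \emph{terminal} otherwise. At level $j$ there are at most $\kappa^j$ active strata and at most $b\kappa^j$ terminal ones. The terminal strata of all levels, together with the active strata of level $J$, partition $X$. Let $Z$ be the part of $P$ in the active strata of level $J$.

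Let $Y$ be terminal. If $C_Y$ misses $\partial H_i$, put $\alpha_{i,Y}=0$. Otherwise the convex set $C_Y\cap\partial H_i$ misses the other hyperplanes, so each $\one_{H_{i'}}$ with $i'\ne i$ is constant on it. Fix the other arguments of $\Phi$ at these constants, and let $\alpha_{i,Y}\in\{-1,0,1\}$ be the change in $\Phi$ when its $i$th argument goes from $0$ to $1$.

The segment between two points of $Y$ lies in $C_Y$, so it crosses the hyperplanes one at a time. At a crossing of $\partial H_i$, the functions $\Phi(\one_{H_1},\dots,\one_{H_k})$ and $\alpha_{i,Y}\one_{H_i}$ have the same jump. Hence $\one_P-\sum_i\alpha_{i,Y}\one_{H_i}$ is constant on $Y$. Let $S_{ij}^\pm$ be the union of the terminal strata of level $j$ with $\alpha_{i,Y}=\pm1$. Since $\one_Y\in V$, Eq.\ \eqref{eq:dec} follows.

Let $\mathcal S_j$ and $\mathcal Z$ consist of all sets obtained in this way. The sets $S_{ij}^\pm$ are determined by $\Phi$ and by the types of the at most $2b^j$ cells of levels $1,\dots,j$. That a given sign vector is attained on a cell is a fixed first-order statement about the coefficients of the $\ell_i$ and of the inequalities defining the cell. Applying Fact \ref{f:sign} to each of the $3^k$ sign vectors gives $|\mathcal S_j|\le C^j$. In the same way, there are at most $C^J\le n^C$ possibilities for the collection of active strata of level $J$. There are at most $Cn^{dk}$ sets $P\cap X$, so $|\mathcal Z|\le n^C$.
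\end{proof}

The second effect is that the variance falls geometrically with the level.

\begin{lemma}\label{lem:var}
For $S\in\mathcal S_j$ and every half-space $H$,
\[
\dist(\one_{S\cap H},V)^2\le Cn^{2\gamma}4^{-j}.
\]
Moreover, $|Z|\le Cn^{2\gamma}4^{-J}$ for all $Z\in\mathcal Z$.
\end{lemma}

\begin{proof}
If $S$ is any union of at most $b\kappa^j$ strata of level $j$, then Eq.\ \eqref{eq:b} gives
\begin{equation}\label{eq:size}
\frac{|S|}{q_j}\le\frac{b\kappa^j(4/b)^jn}{q_j}\le b\,\varepsilon^{-1/d}n^{1-1/d}4^{-j}.
\end{equation}
For each of these strata $Y$, choose $H_Y\in\mathcal N(Y,q_j)$ agreeing with $H$ on all but at most $|Y|/q_j$ points of $Y$. The vector $\one_{S\cap H}-\sum_Y\one_{Y\cap H_Y}$ has entries in $\{-1,0,1\}$, and at most $|S|/q_j$ of them are nonzero. This proves the first bound. The second follows from Eq.\ \eqref{eq:size} at $j=J$, because $q_J\le C$.
\end{proof}

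\subsection{Refined strata yield colorings of optimal order}

We combine the two lemmas with the chaining over half-spaces used in \cite{Mat95}.

\begin{theorem}\label{thm:poly}
For all $d\ge2$, $k\ge1$ and $n\ge1$,
\[
\disc(n,\mathcal P_k)\le C_{d,k}\,n^{1/2-1/(2d)}.
\]
\end{theorem}

\begin{proof}
Let $n\ge n_0$ and $x_0\in[-1,1]^X$. We first find $x\in[-1,1]^X$, with at least half of its coordinates equal to $\pm1$, such that
\begin{equation}\label{eq:partial}
|\langle x-x_0,\one_P\rangle|\le Cn^\gamma\qquad\text{for all }P\in\mathcal P_k.
\end{equation}

Put $\mathcal N_t=\mathcal N(X,4^tn^{1/d})$ for $0\le t\le\lceil\log_4n\rceil$. The last of these families represents every half-space exactly on $X$. For $t\ge1$ and $H\in\mathcal N_t$, fix $H'\in\mathcal N_{t-1}$ differing from $H$ on at most $4^{1-t}n^{2\gamma}$ points. A \emph{link of order} $(j,t)$ is a vector of the form
\[
\one_{S\cap H}\quad(t=0),\qquad\qquad \one_{S\cap H}-\one_{S\cap H'}\quad(t\ge1),
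\]
with $S\in\mathcal S_j$ and $H\in\mathcal N_t$. For $S\in\mathcal S_j$ and an arbitrary half-space $H$, the vector $\one_{S\cap H}$ is a telescoping sum with one link for each $t$.

There are at most $C^{j+t}n$ links of order $(j,t)$. Lemma \ref{lem:var} and the choice of $H'$ show that each such link $u$ satisfies
\begin{equation}\label{eq:link}
\dist(u,V)^2\le Cn^{2\gamma}\min\{4^{-j},4^{-t}\}\le Cn^{2\gamma}2^{-j-t}.
\end{equation}

Apply Fact \ref{f:lm} with three groups of vectors, where $L$ is a large constant:
\begin{enumerate}
\item a basis of $V$, with $\theta=0$;
\item the projection onto $V^\perp$ of each link of order $(j,t)$, with $\theta=L\sqrt{j+t}$;
\item the vectors $\one_Z$ for $Z\in\mathcal Z$, with $\theta=L\sqrt{\log n}$.
\end{enumerate}
By Eq.\ \eqref{eq:dim}, the sum in Fact \ref{f:lm} is at most
\[
\frac n{32}+n\sum_{j\ge1,\,t\ge0}\bigl(Ce^{-L^2/16}\bigr)^{j+t}+n^{C-L^2/16}\le\frac n{16}
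\]
when $L$ is large enough.

The resulting $x-x_0$ is orthogonal to $V$. Its inner product with a link therefore equals its inner product with the projected link. Eqs.\ \eqref{eq:dec} and \eqref{eq:link} and Lemma \ref{lem:var} give
\[
|\langle x-x_0,\one_P\rangle|\le Cn^\gamma\Bigl(\sum_{j\ge1,\,t\ge0}\sqrt{j+t}\;2^{-(j+t)/2}+2^{-J}\sqrt{\log n}\Bigr).
\]
The series converges and $\log n\le CJ$. This proves Eq.\ \eqref{eq:partial}.

Now start from $x_0=0$ and repeat this step on the points whose coordinates are not yet $\pm1$, rebuilding the strata each time. Their number at least halves at every step. When fewer than $n_0$ remain, round them arbitrarily. The total error is at most $C\sum_{i\ge0}(n/2^i)^\gamma+2n_0\le Cn^\gamma$.
\end{proof}

\subsection{Sample size extension}

As in \cite{Shields}, the sample size need not be fixed in advance.

\begin{theorem}\label{thm:seq}
For every Borel probability measure $\mu$ on $\R^d$ there is a sequence $x_1,x_2,\dots$ in its support such that, for all $N\ge1$,
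\[
D(\{x_1,\dots,x_N\},\mu,\mathcal P_k)\le C_{d,k}\,N^{-1/2-1/(2d)}.
\]
\end{theorem}

\begin{proof}
Call a set $Y$ \emph{good} if $|Y|\,D(Y,\mu,\mathcal P_k)\le C_*|Y|^\gamma$. If $C_*$ is large, good sets of every size exist by Lemma \ref{lem:half}(b) and Theorem \ref{thm:poly}. Since $2^{-\gamma}>1/2$, we may also require $C_*/2+C\le2^{-\gamma}C_*$, with $C$ the constant of Theorem \ref{thm:poly}. Lemma \ref{lem:half}(a) then splits every good set of even size into two good halves.

Concatenate good sets of sizes $1,2,4,\dots$, ordering each by recursive halving. The first $N$ terms form a disjoint union of good sets whose sizes are powers of two, with at most two sets of each size. Their counting errors sum to at most $CN^\gamma$.
\end{proof}

\section{Balls retain the logarithm}

The extra parameters of a polytope matter only near its edges. The radius of a ball matters along its whole boundary, and we now show that this forces the logarithm.

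Two ideas are adapted from the work on axis-parallel boxes. Following Wengiel \cite{Wengiel}, we bound a Gaussian small-ball probability using a nonlinear test function whose response is nearly linear. As in Ullrich \cite{Ullrich}, a bad measure is then found because there are too few quadrature rules to serve a large family of measures.

\subsection{A random field on the strata}

Let $R$ be a large multiple of $3$, and put $M=R^d$ and $A=R^{d-1}$. Divide $Q=[0,R]^d$ into $M$ unit cubes $Q_z=z+[0,1]^d$. Let $g=\sum_zg_z\one_{Q_z}$ with independent standard normal $g_z$.

Fix a smooth probability density $\psi$ supported in the unit ball, and set $G=g*\psi$. The linear map $\Gamma:(g_z)\mapsto G$ from $\R^M$ to $L^2(\R^d)$ has norm at most one. Norms and distances in this section are those of $L^2(\R^d)$. Define the closed, convex, symmetric set
\[
\mathcal K_\tau=\Bigl\{f\in L^2(\R^d):\ \Bigl|\int_Bf\Bigr|\le\tau\ \text{ for all }B\in\mathcal B\Bigr\}.
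\]

We use two standard Gaussian inequalities \cite{Bogachev}. A $1$-Lipschitz function of a standard Gaussian vector has variance at most one, and falls below its mean by at least $s$ with probability at most $e^{-s^2/2}$. Anderson's inequality states that translating a closed, convex, symmetric set cannot increase its centered Gaussian measure.

\begin{lemma}\label{lem:gauss}
There is $\delta=\delta(d)>0$ such that, for all large $R$ and some $\tau\ge c\sqrt{A\log R}$,
\[
\Pr\bigl[\dist(G,\mathcal K_\tau)\le2\delta\sqrt M\bigr]\le e^{-\delta^2M/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: test functions.} Let $h(x)=\prod_i\sgn x_i$ on $[-\frac12,\frac12]^d$, and $h=0$ elsewhere. Choose $\omega=(v,r)$ uniformly in $[R/3,2R/3]^d\times[R/8,R/4]$, and put
\[
a_\omega=\one_{B(v,r)}*h .
\]
Since $\|h\|_1=1$, we have $|a_\omega|\le1$, and $|\langle a_\omega,f\rangle|\le\tau$ for $f\in\mathcal K_\tau$. Since $\int h=0$, the function $a_\omega$ is supported within distance $\sqrt d$ of the sphere $\partial B(v,r)$. Thus $\|a_\omega\|^2\le CA$.

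In terms of the Bessel function $J_{d/2}$,
\[
|\widehat{\one_{B(v,r)}}(\xi)|=(r/|\xi|)^{d/2}\,|J_{d/2}(2\pi r|\xi|)|\le C\sqrt A\,|\xi|^{-(d+1)/2}.
\]
Also $|\widehat h(\xi)|\le\min\{1,C|\xi|^d\}$. Hence $\|\widehat{a_\omega}\|_\infty\le C\sqrt A$. Plancherel's theorem in the variable $v$ gives
\begin{equation}\label{eq:bessel}
\E_\omega\langle a_\omega,f\rangle^2\le C\frac AM\|f\|^2\qquad\text{for all }f\in L^2(\R^d).
\end{equation}

\emph{Step 2: variances.} The variance of $\langle a_\omega,G\rangle$ is
\[
\sigma_\omega^2=\|\Gamma^*a_\omega\|^2=\sum_z\langle a_\omega,\one_{Q_z}*\psi\rangle^2\le CA.
\]
The sum may be extended over all of $\mathbb Z^d$, because the support of $a_\omega$ is far from the complement of $Q$. The center $v$ is uniform modulo $\mathbb Z^d$, so
\[
\E_v\sigma_\omega^2=\int|\widehat{\one_{B(0,r)}}|^2\,|\widehat h|^2\,|\widehat\psi|^2\,|\widehat{\one_{Q_0}}|^2\,d\xi .
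\]
The last three factors are bounded below on a fixed small ball that lies near the origin and avoids the coordinate hyperplanes. On that ball the average of the first factor over $r$ is at least $cA$, by the asymptotic formula
\[
J_{d/2}(s)^2=\frac2{\pi s}\Bigl(\cos^2\bigl(s-(d+1)\pi/4\bigr)+O(1/s)\Bigr).
\]
Therefore $\E_\omega\sigma_\omega^2\ge cA$. Together with the upper bound, this shows that the event $\sigma_\omega^2\ge c_1A$ has probability at least $c$, for some constant $c_1>0$. From now on $\omega$ is conditioned on this event. Upper bounds on probabilities, and Eq.\ \eqref{eq:bessel}, change only by a constant factor.

\emph{Step 3: correlations.} Let $\omega'=(v',r')$ be an independent copy of $\omega$. The correlation of $\langle a_\omega,G\rangle$ and $\langle a_{\omega'},G\rangle$ is
\[
\rho=\frac{\langle a_{\omega'},\Gamma\Gamma^*a_\omega\rangle}{\sigma_\omega\sigma_{\omega'}}.
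\]
Eq.\ \eqref{eq:bessel} gives
\begin{equation}\label{eq:two}
\E\langle a_\omega,a_{\omega'}\rangle^2\le CA^2/M,\qquad\E\rho^2\le C/M.
\end{equation}

The entries of $\Gamma^*a_\omega$ are bounded by one and vanish unless $Q_z$ is within bounded distance of $\partial B(v,r)$. Hence $|\rho|$ is at most $C/A$ times the volume of
\[
\bigl\{x:\ \bigl||x-v|-r\bigr|\le C,\ \ \bigl||x-v'|-r'\bigr|\le C\bigr\}.
\]
Put $\Delta=|v-v'|$. This set is empty if $|r-r'|>\Delta+C$. In general, write its points as $x=v+s\theta$ with $|\theta|=1$ and $|s-r|\le C$. For fixed $s$, the condition
\[
s^2+2s\,\theta\cdot(v-v')+\Delta^2=r'^2+O(R)
\]
confines $\theta\cdot(v-v')/\Delta$ to an interval of length $C/\Delta$. These directions have spherical measure at most $C\Delta^{-1/2}$, so $|\rho|\le C\Delta^{-1/2}$.

Put $p=R^{-1/(d+3)}$, and separate the cases $\Delta>1/p$ and $\Delta\le1/p$. This yields
\begin{equation}\label{eq:six}
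\E\rho^6\le Cp^2\,\E\rho^2+C(pR)^{-(d+1)}\le Cp^2/M .
\end{equation}
The exponent $d+1$ is where the variable radius is used.

\emph{Step 4: thresholding.} Let $\zeta$ be standard normal, and define $\lambda$ by $\Pr[|\zeta|>\lambda]=p$. For large $R$ we have $\lambda\ge\max\{1,c\sqrt{\log R}\}$. Put $\phi(u)=\sgn(u)\one_{\{|u|>\lambda\}}$.

Let $\beta_m$ be the coefficients of $\phi$ in the orthonormal Hermite basis. They vanish for even $m$, their squares sum to $p$, and $\beta_1=\E[|\zeta|\one_{\{|\zeta|>\lambda\}}]\le2\lambda p$. For a standard normal pair $\zeta,\zeta'$ with correlation $\rho$, it follows that
\[
|\E\,\phi(\zeta)\phi(\zeta')|=\Bigl|\sum_m\beta_m^2\rho^m\Bigr|\le4\lambda^2p^2|\rho|+p|\rho|^3 .
\]
Put $\phi_\omega=\phi(\langle a_\omega,G\rangle/\sigma_\omega)$ and $W=\E_\omega[\phi_\omega a_\omega]$. By Cauchy--Schwarz and Eqs.\ \eqref{eq:two} and \eqref{eq:six},
\begin{equation}\label{eq:W}
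\E\|W\|^2\le\E\Bigl[|\langle a_\omega,a_{\omega'}\rangle|\bigl(4\lambda^2p^2|\rho|+p|\rho|^3\bigr)\Bigr]\le CA\lambda^2p^2/M .
\end{equation}

Set $\tau=\frac12\lambda\sqrt{c_1A}$. Then $\phi_\omega\langle a_\omega,G\rangle\ge2\tau|\phi_\omega|$. For every $f\in\mathcal K_\tau$,
\[
\|W\|\,\|G-f\|\ge\langle W,G-f\rangle\ge\tau\,\E_\omega|\phi_\omega| .
\]
Minimize over $f$, take expectations in $G$, and apply Cauchy--Schwarz:
\[
\tau^2p^2\le\E\|W\|^2\cdot\E\dist(G,\mathcal K_\tau)^2 .
\]
By Eq.\ \eqref{eq:W}, $\E\dist(G,\mathcal K_\tau)^2\ge cM$. The distance is a $1$-Lipschitz function of $(g_z)$, so its variance is at most one. Its mean is therefore at least $3\delta\sqrt M$ for some $\delta>0$ and all large $R$. The concentration inequality completes the proof.
\end{proof}

\subsection{Lower bounds for samples and colorings}

The following count is proved in the Appendix.

\begin{lemma}\label{lem:cover}
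Fix $T\ge1$ and let $1\le N\le M$. Consider the functions $y*\psi$, where $y$ is a nonnegative measure on $Q$ supported on at most $N$ points and of mass at most $4TM$. They can be covered by $\exp(C\sqrt{NM})$ balls of radius $C\sqrt N$ in $L^2(\R^d)$, where $C=C(d,T)$.
\end{lemma}

\begin{theorem}\label{thm:balls}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] For every $N\ge2$ there is a probability measure $\mu$ on $[0,1]^d$, with density between $1/2$ and $2$, such that
\[
\sup_{B\in\mathcal B}\Bigl|\sum_{l=1}^Nw_l\one_B(x_l)-\mu(B)\Bigr|\ge c_d\,N^{-1/2-1/(2d)}\sqrt{\log N}
\]
for all $x_1,\dots,x_N\in[0,1]^d$ and all weights $w_l\ge0$ with sum one.
\item[(b)] $\disc(n,\mathcal B)=\Theta_d\bigl(n^{1/2-1/(2d)}\sqrt{\log n}\bigr)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose $T=T(d)\ge1$ with $\E(|\zeta|-T)_+^2\le\delta^2/2$. Let $\tilde g$ be $g$ with its values truncated to $[-T,T]$. By Markov's inequality, $\|g-\tilde g\|\le\delta\sqrt M$ with probability at least $1/2$.

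Let $R$ be the least multiple of $3$ with $R^d\ge KN$, where $K=K(d)$ is a large constant. We can choose $K$ so that Lemma \ref{lem:gauss} applies, $e^{-\delta^2M/4}<1/2$, and the cover in Lemma \ref{lem:cover} has radius at most $\delta\sqrt M$ and at most $e^{\delta^2M/4}$ centers.

Let $\nu$ have density $3T+\tilde g$ on $Q$. Its mass $m$ lies in $[2TM,4TM]$. Rescaling $\nu/m$ to the unit cube gives a probability measure $\mu$ with density in $[1/2,2]$.

Suppose that $\|g-\tilde g\|\le\delta\sqrt M$ and that some rule has error at most $\tau/(4TM)$ for $\mu$. Rescale this rule to $Q$ and multiply its weights by $m$. The resulting measure $y$ satisfies $|\nu(B)-y(B)|\le\tau$ for all balls. Averaging over translates gives $(\nu-y)*\psi\in\mathcal K_\tau$. Now
\[
G=(\nu-y)*\psi+(g-\tilde g)*\psi+y*\psi-3T\,\one_Q*\psi .
\]
Hence some center $f$ of the cover satisfies
\[
\dist\bigl(G-f+3T\,\one_Q*\psi,\ \mathcal K_\tau\bigr)\le2\delta\sqrt M .
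\]
The centers do not depend on $G$, and a closed neighborhood of $\mathcal K_\tau$ is convex and symmetric. By Anderson's inequality, Lemma \ref{lem:gauss} and a union bound, this event has probability at most $e^{-\delta^2M/4}<1/2$.

For some realization of $g$, therefore, every rule has error greater than
\[
\frac{\tau}{4TM}\ge cR^{-(d+1)/2}\sqrt{\log R}\ge cN^{\gamma-1}\sqrt{\log N}.
\]

(b) The upper bound is Eq.\ \eqref{eq:mww}. Part (a) and Lemma \ref{lem:half}(b) give
\[
c_dN^\gamma\sqrt{\log N}\le\sum_{i\ge0}2^{-i}\disc(2^{i+1}N,\mathcal B).
\]
By Eq.\ \eqref{eq:mww} and $\gamma<1$, there is a constant $i_0$ such that the terms with $i\ge i_0$ contribute at most half of the left side. The other terms sum to at most $2\disc(2^{i_0}N,\mathcal B)$. Taking $N=\lfloor n/2^{i_0}\rfloor$ and using monotonicity proves the lower bound for large $n$.
\end{proof}

\subsection{Scope of the lower bound}

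Theorem \ref{thm:balls} determines the combinatorial discrepancy of balls and their discrepancy for the worst measure. By stereographic projection, part (b) also holds for spherical caps on $S^d$.

The density in part (a) depends on $N$, and the proof relies on its randomness. The argument does not exclude specially structured point sets that avoid the logarithm for the exactly uniform measure on the cube or the sphere. That question is not settled here.

\section{Applications}

\subsection{Rotated boxes in the unit cube}

Let $\mu$ be the uniform measure on $[0,1]^d$, and let $\mathcal R$ be the family of boxes in arbitrary position. Every $N$-point set in the cube satisfies $D(X,\mu,\mathcal R)\ge cN^{-1/2-1/(2d)}$ \cite{Beck87}. This also follows from Alexander's lower bound of the same order for half-spaces \cite{Alexander}, since a large box acts as a half-space on the cube.

Because $\mathcal R\subset\mathcal P_{2d}$, Theorem \ref{thm:seq} gives
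\[
\inf_{|X|=N}D(X,\mu,\mathcal R)=\Theta_d\bigl(N^{-1/2-1/(2d)}\bigr).
\]
In particular, the optimal counting error for rotated rectangles in the plane is $\Theta(N^{1/4})$. The same reasoning gives the exact order for simplices and for polygons with a bounded number of sides.

\subsection{One-bit sensing on the sphere}

Given $z_1,\dots,z_N\in S^d$, encode $x\in S^d$ by the bits $\one_{\{z_l\cdot x\ge0\}}$. The distortion of the encoding is the largest absolute difference, over pairs $x,x'$, between the fraction of differing bits and the geodesic distance divided by $\pi$. Bilyk and Lacey \cite{BL} showed that the least possible distortion is at least $cN^{-1/2-1/(2d)}$. They attained this order up to a factor $\sqrt{\log N}$ by stratified sampling.

The distortion is the discrepancy of the $z_l$, under normalized surface measure, for symmetric differences of two hemispheres. Up to null sets these regions are invariant under $z\mapsto-z$, so we may use the uniform measure on the open upper hemisphere instead. Central projection from that hemisphere to $\R^d$ maps the regions into $\mathcal P_2$. Applying Theorem \ref{thm:seq} to the projected measure shows that the optimal distortion is $\Theta_d(N^{-1/2-1/(2d)})$. One sequence of measurement directions attains this order for every $N$.

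\section{Conclusions}

Nested refinement of strata has been used to remove the factor $\sqrt{\log N}$ from the discrepancy of polyhedral sets of bounded complexity. Strata on which no two bounding hyperplanes meet are handled as half-spaces, and the remaining strata carry geometrically decreasing variance. The bound holds for every measure, and points can be added one at a time. It gives the exact order for rotated boxes and for one-bit sensing.

For balls, the logarithm has been shown to be necessary for colorings and for worst-case bounded densities. Whether it is necessary for the uniform measure remains open.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Assign each atom of $y$ to one cube $Q_z$ containing it. Let $y_z$ be the part assigned to $Q_z$, and let $m_z$ be its mass rounded up to an integer. At most $N$ of the $m_z$ are nonzero, and $\sum_zm_z\le5TM$. The number of possible arrays $(m_z)$ is therefore at most
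\[
\binom MN\binom{\lfloor5TM\rfloor+N}{N}\le\exp\bigl(CN\log(eM/N)\bigr)\le\exp\bigl(C\sqrt{NM}\bigr).
\]

Fix such an array. The function $y_z*\psi$ is supported in the cube of side $3$ concentric with $Q_z$, and its derivatives of orders $0,\dots,2d$ are bounded by $Cm_z$. By the theorem of Kolmogorov and Tikhomirov \cite{KT}, the unit ball of $C^s$ on a $d$-dimensional cube can be covered by $\exp(C\eta^{-d/s})$ sets of uniform diameter at most $\eta$, for $0<\eta\le1$. Taking $s=2d$, the possible functions $y_z*\psi$ fall into at most $\exp(C\sqrt{m_z})$ classes of uniform diameter at most one.

Choose a representative from each class. By Cauchy--Schwarz, the number of ways to select one representative for each $z$ is at most
\[
\exp\Bigl(C\sum_z\sqrt{m_z}\Bigr)\le\exp\bigl(C\sqrt{NM}\bigr).
\]
Replacing each $y_z*\psi$ by its representative produces at most $N$ error functions. Each is bounded by one, and their supports are cubes of side $3$ with bounded overlap. Their sum has $L^2$ norm at most $C\sqrt N$.
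\end{proof}

\end{document}
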